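\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsfonts,latexsym}

\title{Equivariant Floer cohomology and the Rasmussen invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{corollary}{Corollary}

\def\C{\mathbb C}
\def\Q{\mathbb Q}
\def\S{\mathbb S}
\def\lra{\longrightarrow}
\def\cF{\mathcal{F}}
\def\cA{\mathcal{A}}
\def\cD{\mathcal{D}}
\def\rH{\mathrm{H}}
\def\HH{\mathrm{HH}}
\def\HF{\mathrm{HF}}
\def\CF{\mathrm{CF}}
\def\Kh{\mathrm{Kh}}
\def\Fuk{\mathrm{Fuk}}
\def\Hom{\mathrm{Hom}}
\def\RHom{\mathrm{RHom}}
\def\End{\mathrm{End}}
\def\Ext{\mathrm{Ext}}
\newcommand{\head}[1]{\vspace{0.12in}{\bf #1}}

\begin{document}
\maketitle
\baselineskip 14pt

\begin{abstract}
The group $U(2)$ acts on the nilpotent slices in which Seidel and Smith
defined symplectic Khovanov homology. We prove that, over $\Q,$ the
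equivariant Floer cohomology of their Lagrangians is the link homology
assigned by Khovanov to the equivariant cohomology of the 2-sphere. The
theories of Lee and Bar-Natan are thus $SU(2)$- and $U(1)$-equivariant
Floer cohomology, and the Rasmussen invariant can be defined in
symplectic terms.
\end{abstract}

\begin{center} \emph{AMS Subject Classification: } 57K18, 53D40, 16E40 \end{center}

\head{Frobenius systems of groups.}
Coefficients are rational unless stated otherwise. Let $G$ be a compact
connected Lie group with a homomorphism to $U(2),$ so that $G$ acts on
$\S^2=\mathbb{CP}^1.$ Khovanov [Kh3] observed that the rings
$$R_G=\rH^*(BG), \qquad A_G=\rH^*_G(\S^2)$$
form a rank two Frobenius system, which we call $\cF_G.$ For $G=U(2)$ it is
$$\begin{array}{ll}
R=\Q[h,t], & A=R[X]/(X^2-hX-t),\\
\epsilon(1)=0,\quad \epsilon(X)=1,\qquad &
\Delta(1)=1\otimes X+X\otimes 1-h\,1\otimes 1,
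\end{array}$$
and every other $\cF_G$ is a base change of this one. The subgroup $SU(2)$
gives $h=0,$ the graded form of Lee's theory [L]. The circle
$U(1)=\{\mathrm{diag}(e^{i\theta},1)\}$ gives $t=0,$ Bar-Natan's
theory [BN]. In [Kh3] these three systems are $\cF_5,$ $\cF_3$ and $\cF_7.$

A diagram $D$ of an oriented link $\kappa$ determines a complex $\cF_G(D)$
of free $R_G$-modules, with cohomology $\rH(\kappa,\cF_G).$ We normalize the
homological degree $i$ and the quantum degree $j$ as in [Kh1] and [R],
and grade the complex by $i-j.$ Then $X,h,t$ have degrees $2,2,4.$

The arc algebra $H^n_G$ is defined from $\cF_G$ as in [Kh2]. It has an
idempotent $e_a$ for each crossingless matching $a$ of $2n$ points. The
space $e_aH^n_Ge_b$ is the tensor product of copies of $A_G,$ one for each
of the $c$ circles formed by $a$ and the reflection of $b,$ shifted up by
$n-c.$ Multiplication is given by saddle cobordisms.

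\head{Nilpotent slices.}
Let $p_m(z)=(z-1)\cdots(z-m).$ The manifold $Y_n$ of Seidel and Smith [SS]
is the affine variety of $2\times 2$ matrix polynomials
$$M(z)=z^n+M_1z^{n-1}+\dots+M_n, \qquad \det M(z)=p_{2n}(z).$$
Moving the roots of the determinant gives a monodromy action of the braid
group $Br_{2n}$ on the compact Lagrangians in $Y_n.$ Letting the roots
collide along the arcs of a crossingless matching $a$ gives an iterated
vanishing cycle $L_a\cong(\S^2)^n.$

The group $U(2)$ acts on matrix polynomials by conjugation and preserves
the determinant. We average the K\"ahler potential over $U(2).$ The
monodromy maps are then equivariant, and the $L_a$ are invariant. Suppose
that $\kappa$ is the closure of a braid $\beta\in Br_n$ of writhe
$\mathrm{wr}(\beta),$ and let $\circ$ be the matching by $n$ nested arcs. Put
$$\Kh^k_{\mathrm{symp},G}(\kappa)=
\HF_G^{\,k+n+\mathrm{wr}(\beta)}\bigl(L_\circ,(\beta\times 1)L_\circ\bigr).$$
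Here $\HF_G$ is Borel equivariant Floer cohomology, that is, the cohomology
of $BG$ with coefficients in the Floer complex. Its construction is
given below.

\begin{theorem}\label{main}
For every oriented link $\kappa$ there is an isomorphism of graded
$R_G$-modules
$$\Kh_{\mathrm{symp},G}(\kappa)\cong \rH(\kappa,\cF_G).$$
It is induced by a quasi-isomorphism of the underlying differential graded
$R_G$-modules.
\end{theorem}

\begin{corollary}\label{ras}
Let $\kappa$ be a knot and let $G$ be $SU(2)$ or $U(1).$ The lowest degree
of a nontorsion element of the $R_G$-module $\Kh_{\mathrm{symp},G}(\kappa)$
is $-s(\kappa)-1,$ where $s$ is the Rasmussen invariant.
\end{corollary}

Theorem~\ref{main} will be deduced from a statement about the equivariant
Fukaya category of $Y_n.$

\begin{theorem}\label{formal}
The $R_G$-linear $A_\infty$-algebra
$\cA^n_G=\bigoplus_{a,b}\CF_G(L_a,L_b)$ is quasi-isomorphic to $H^n_G,$
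compatibly with the idempotents.
\end{theorem}

For the trivial group both theorems are due to Abouzaid and Smith [AS1],
[AS2]. We use their work and its extension by Mak and Smith [MS]. The
equivariant question goes back to [Kh3], where it is reported that Seidel
and Smith had considered a geometric version of the $SU(2)$ theory.
Hendricks, Lipshitz and Sarkar [HLS] constructed $O(2)$-equivariant
symplectic Khovanov homology over $\mathbb F_2.$ For recent work on
symmetries of the $sl(N)$ analogue see [AHM]. To our knowledge no
equivariant symplectic theory has been identified with Lee's or
Bar-Natan's, and no Floer-theoretic description of $s$ was known. The
candidates from Heegaard Floer and instanton homology turned out to differ
from $s$ [HO], [Go].

The proof treats equivariant Floer theory as a deformation of the ordinary
one. The arc algebra itself has too many deformations for this to be of
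direct use. However, the circle action survives when we add marked points
on which no arcs end. With many such points, the deformations are governed
by symmetric polynomials in $n$ variables modulo changes of coordinates,
and only one of them is nondegenerate. We prove this first and turn to
symplectic geometry afterwards.

\head{Arc algebras with rays.}
Fix $n\ge 1$ and $m\ge 2n.$ We recall the algebras of [BS1]. A
\emph{weight} is a sequence of $n$ symbols $\vee$ and $m-n$ symbols
$\wedge.$ Its cup diagram is obtained by repeatedly joining neighboring
unmatched pairs $\vee\wedge$ by cups and attaching rays to the remaining
points. We call a weight \emph{compact} if it has $n$ cups.

The extended arc algebra $K=K_{n,m}$ is finite-dimensional and positively
graded, and $K_0$ is spanned by orthogonal idempotents $e_\lambda$ indexed
by the weights. Let $\varepsilon$ be the sum of the $e_a$ over compact
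weights $a,$ and put
$$H=H_{n,m}=\varepsilon K\varepsilon.$$
This algebra lives in degrees $0,\dots,2n.$ Crossingless matchings of $2n$
points become compact weights when $m-2n$ symbols $\wedge$ are appended.
We need three known facts.

\vspace{0.05in}
(K1) The algebra $K$ is Koszul [BS2]. A degree one basis element connects
two weights that differ by exchanging the ends of a cup. Hence
$e_\lambda Ke_\mu$ lives in degrees congruent to $\ell(\lambda)-\ell(\mu)$
modulo $2,$ where $\ell$ is the sum of the positions of the symbols $\vee.$

\vspace{0.05in}
(K2) Over $\C,$ the category of finite-dimensional $K$-modules is
equivalent to that of Schubert-constructible perverse sheaves on the
Grassmannian $\mathrm{Gr}(n,m),$ see [Br] and [St, Theorem 5.8.1]. By [Gi]
and [BGS, Sections 3.3, 3.4], the Koszul dual of $K$ is therefore
$$T=\End_Z\Bigl(\bigoplus_\lambda \mathrm{IH}_\lambda\Bigr),\qquad
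Z=\rH^*(\mathrm{Gr}(n,m),\C),$$
where the $\mathrm{IH}_\lambda$ are the intersection cohomology groups of
the Schubert varieties.

\vspace{0.05in}
(K3) The algebra $K$ is an $(m-2n-1)$-faithful cover of $H$
[BDDHMS, Theorem A]. In particular, the natural map
$K\to\RHom_H(\varepsilon K,\varepsilon K)$ is an isomorphism on cohomology
in degrees at most $m-2n-1.$
\vspace{0.05in}

Bar-Natan's deformation extends to diagrams with rays.

\begin{prop}\label{model}
There is a graded $\Q[h]$-algebra $\widetilde H,$ free over $\Q[h],$ with
$\widetilde H/h\widetilde H\cong H_{n,m}$ and
$e_a\widetilde He_a\cong A_{U(1)}^{\otimes n}$ for all compact $a.$ Its
idempotent subalgebra on the matchings of the first $2n$ points is
$H^n_{U(1)}.$
\end{prop}

\emph{Proof:} Add a platform of $m-2n$ points on the left and join the
rays to it. This turns compact weights into crossingless matchings of
$2(m-n)$ points. Let $B$ be the idempotent subalgebra of $H^{m-n}_{U(1)}$
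on these matchings. By its definition in [BS1, Section 4], $H_{n,m}$ is the
quotient of $B/hB$ by the span of the oriented circle diagrams that have a
symbol $\wedge$ on the platform.

Two points of one oriented circle carry the same symbol exactly when their
positions have the same parity. A circle labelled $1$ carries $\vee$ at
its leftmost point. So the quotient has the following description. The
space $e_aBe_b$ is killed if some circle meets the platform in points of
both parities. Otherwise $X$ is set to zero on the circles that meet the
platform.

Let $X_j\in B$ be the central element that places $X$ on the circle through
the $j$-th point. In $B[h^{-1}]$ the elements $X_j/h$ are central
idempotents. Let $\pi$ be the product over the platform of $X_j/h$ for
even $j$ and of $1-X_j/h$ for odd $j.$ Put $\widetilde H=\pi B.$
Multiplication by $\pi$ kills $e_aBe_b$ if some circle meets the platform
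in points of both parities. Otherwise it sets $X$ equal to $0$ or $h$ on
each circle that meets the platform, and leaves one free factor $A_{U(1)}$
for each remaining circle. All the claims follow. $\square$

\head{Hochschild cohomology.}
Let $B$ be $K$ or $H.$ Denote by $C^d_w(B)$ the space of $B_0$-bimodule maps
$$(B/B_0)^{\otimes(d+w)}\lra B$$
that lower the degree by $w,$ where tensor products are taken over $B_0.$
We call $d$ the \emph{total degree,} $w$ the \emph{order} and $d+w$ the
\emph{arity} of such a cochain. The Hochschild differential $\delta$ raises
$d$ by one and preserves $w,$ and we write $\HH^d_w(B)$ for the cohomology.
The Gerstenhaber bracket maps $C^d_w\otimes C^{d'}_{w'}$ to
$C^{d+d'-1}_{w+w'}.$ By (K1) only even orders occur, so the grading of $B$
contributes no signs.

\begin{prop}\label{hoch}
The algebra $K$ has the following properties.
\begin{enumerate}
\item $\HH^d_w=0$ for $d<0.$
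\item $\HH^0_2$ is one-dimensional.
\item If $\zeta$ spans $\HH^0_2,$ then
$[\,\cdot\,,\zeta]:\HH^1_w\to\HH^0_{w+2}$ is surjective for every $w\ge 0.$
\end{enumerate}
\end{prop}

\emph{Proof:} We may work over $\C.$ Let $W_k\subset K_1^{\otimes k}$ be the
subspace dual to $T_k.$ Since $K$ is Koszul, restricting cochains to the
spaces $W_k$ is a surjective quasi-isomorphism onto the Koszul complex.
The term of that complex in total degree $d$ and order $w$ is
$$\Hom_{K_0\text{-}K_0}(W_{d+w},K_d)\subset T_{d+w}\otimes K_d.$$
It vanishes for $d<0,$ which proves (1).

Let $\theta\in T_1\otimes K_1$ be the canonical element. The Koszul
differential is $f\mapsto\theta f-(-1)^df\theta.$ For $d=0$ the cocycles are
the central elements of $T$ of degree $w.$ For $d=1$ a cochain is a map
$T_1\to T_{w+1}.$ Since $K_2$ is dual to the space of relations of $T,$ such
a map is a cocycle exactly when it extends to a $T_0$-linear derivation of
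$T.$ One of the modules $\mathrm{IH}_\lambda$ is $Z$ itself, so the center of
$T$ is $Z.$ Hence $\HH^0_w=\rH^w(\mathrm{Gr}(n,m)),$ which proves (2).

Next we compute the bracket. Let $\xi\in C^1_w$ and $\zeta\in C^0_2$ be
cocycles, and evaluate $[\xi,\zeta]$ on elements
$\alpha_1,\dots,\alpha_{w+2}$ of degree one. On such elements $\zeta$ takes
values in $K_0,$ so the terms in which $\zeta$ is inserted into $\xi$ vanish.
Up to a common sign, what remains is
$$\zeta\bigl(\xi(\alpha_1,\dots,\alpha_{w+1}),\alpha_{w+2}\bigr)+
\zeta\bigl(\alpha_1,\xi(\alpha_2,\dots,\alpha_{w+2})\bigr).$$
As an element of $T_{w+2},$ this is the derivation $\xi$ applied to the
central element $\zeta.$

It remains to construct enough derivations of $T.$ Let $\eta_d$ and $q_d$
denote the complete symmetric polynomials and the power sums. Then
$$Z=\C[y_1,\dots,y_n]^{S_n}/(\eta_d:\ d>m-n),$$
and we may take $\zeta=q_1.$ For $k\ge0$ let
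$v_k=\sum_j y_j^{k+1}\partial/\partial y_j.$ Differentiating the generating
function of the $\eta_d$ and applying Newton's identity, we get
\begin{equation}\label{witt}
v_k\eta_d=\sum_{r=1}^d q_{k+r}\eta_{d-r}
=(d+k)\eta_{d+k}-\sum_{r=1}^k q_r\eta_{d+k-r}
\end{equation}
in any number of variables. In particular, $v_k$ acts on $Z.$

The Schubert variety $\{V:\dim V\cap\C^{i_j}\ge j\},$ where
$i_1<\dots<i_n,$ is resolved by the variety of flags
$V_1\subset\dots\subset V_n$ with $\dim V_j=j$ and $V_j\subset\C^{i_j}.$
This is a tower of projective bundles, with cohomology ring
$$N=\C[y_1,\dots,y_n]\big/\bigl(\eta_d(y_1,\dots,y_j):\ 1\le j\le n,\
d>i_j-j\bigr).$$
By (\ref{witt}), $v_k$ acts on $N.$ By the decomposition theorem,
$\mathrm{IH}_\lambda$ is a direct summand of the graded $Z$-module $N.$
Composing $v_k$ with the inclusion and the projection gives a homogeneous
operator $\nabla_k$ on $\mathrm{IH}_\lambda$ such that
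$$\nabla_k(fx)=v_k(f)x+f\nabla_k(x)\qquad\text{for } f\in Z.$$
For $f\in Z,$ the commutator with $f\nabla_k$ is therefore a $T_0$-linear
derivation of $T.$ It sends $\zeta$ to $fq_{k+1}.$ In characteristic zero
the power sums generate the symmetric polynomials, so these elements span
the positive degree part of $Z.$ This proves (3). $\square$

\vspace{0.1in}

\emph{Remark:} The relation between graded deformations of a Koszul algebra
and the center of its dual is studied in [BLPPW]. Barmeier and Wang [BW]
used Koszul duality to study $\HH^2_w(K),$ and showed that it need not
vanish for $w>0.$ The operators $v_k$ appear in link homology in [KR].

\begin{prop}\label{stable}
The restriction $\HH^d_w(K)\to\HH^d_w(H)$ preserves brackets and is an
isomorphism when $d+w\le m-2n-1.$
\end{prop}

\emph{Proof:} Restriction to an idempotent subalgebra commutes with the
insertion of one cochain into another, which gives the first claim. By
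(K3), in cohomological degrees at most $m-2n-1$ the Hochschild cohomology
of $K$ agrees with the cohomology of
$$\RHom_{K\otimes K^{op}}\bigl(K,\RHom_H(\varepsilon K,\varepsilon K)\bigr)
\cong\RHom_{H\otimes K^{op}}(\varepsilon K,\varepsilon K).$$
The right $K$-module $\varepsilon K$ is projective with endomorphism ring
$H,$ so the last complex is $\RHom_{H\otimes H^{op}}(H,H).$ These two
identifications are induced by multiplication by $\varepsilon$ on the left
and on the right. The resulting map is thus the restriction. $\square$

\vspace{0.1in}

The rays are necessary. Property (1) fails for $H_{1,2}=\Q[X]/(X^2),$ where
the deformation $X^2=t$ gives a nonzero class in $\HH^{-2}_4.$

\head{Rigidity.}
By a \emph{deformation} of $H=H_{n,m}$ we mean a minimal, strictly unital,
$\Q[h]$-linear $A_\infty$-structure $\mu=(\mu_2,\mu_3,\dots)$ on
$H\otimes\Q[h]$ over the idempotents $e_a,$ whose reduction modulo $h$ is
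the algebra $H$ with no higher products. As always, $\deg h=2.$ We call
$\mu$ \emph{nondegenerate} if the rings $(e_aHe_a\otimes\Q[h],\mu_2)$ have
no nonzero nilpotent elements. The algebra $\widetilde H$ is a
nondegenerate deformation with $\mu_k=0$ for $k>2.$

\begin{prop}\label{rigid}
Fix $n\ge 1$ and $k\ge2,$ and let $m$ be sufficiently large. If $\mu$ and
$\nu$ are nondegenerate deformations of $H_{n,m},$ then $\mu$ is
$\Q[h]$-linearly $A_\infty$-isomorphic to a deformation that agrees with
$\nu$ in all arities up to $k.$
\end{prop}

\emph{Proof:} A nonzero cochain of arity at most $k$ has order at most
$2nk,$ so it is enough to make $\mu$ and $\nu$ agree in those orders. Take
$m$ so large that Proposition~\ref{stable} applies in arities up to $2nk.$
We can then use Proposition~\ref{hoch} for $H$ throughout the argument.

Decompose $\mu$ by order. The part of order $0$ is the product $\mu^{(0)}$
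of $H.$ For $w>0,$ the part of order $w$ is a finite sum
$\sum_{j\ge1}h^jc_j$ with $c_j\in C^{2-2j}_w$ of arity at least two.

Let $b=\sum_{j\ge0}h^jb_j,$ where $b_j\in C^{1-2j}_w$ has positive arity,
$w>0$ and $\delta b_0=0.$ Then $\exp(\mathrm{ad}\,b)\mu$ is a deformation
isomorphic to $\mu.$ It agrees with $\mu$ in orders below $w,$ and differs
from it by $[b,\mu^{(0)}]=\pm\delta b$ in order $w.$ So we are free to
change the cochains $c_j$ by coboundaries without affecting lower orders.

The part of order $2$ is $h\zeta$ for a cocycle $\zeta\in C^0_2.$ We claim
that $\zeta$ is not exact. If it were, we could remove it. The
$A_\infty$-equation would then say that the part $hc_1+h^2c_2$ of order $4$
is closed. Since $\HH^{-2}_4=0,$ we could remove $c_2$ as well, and obtain
$\mu_2\equiv\mu^{(0)}$ modulo $h^3.$ Let $x\in e_aHe_a$ be the element that
places $X$ on one circle. Then $\mu_2(x,x)$ would have degree $4$ and be
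divisible by $h^3,$ so it would vanish. This contradicts nondegeneracy.

The same applies to $\nu,$ so the two classes in the line $\HH^0_2$ differ
by a nonzero factor. For $c\in\Q^\times,$ multiply the degree $r$ part of
$e_aHe_b$ by $c^{(r+\ell(a)-\ell(b))/2}.$ This is an automorphism of $H,$
and it rescales $C^0_2$ by $c^{-1}.$ After applying such an automorphism
and adding a coboundary, we may assume that $\mu$ and $\nu$ have the same
part $h\zeta$ of order $2.$

Now suppose that $\mu$ and $\nu$ agree in orders below $w,$ where $w\ge4.$
Subtracting their $A_\infty$-equations shows that their difference
$\sum_j h^jc_j$ in order $w$ is closed. For $j\ge2$ the cocycle $c_j$ has
negative total degree, so it is exact. By Proposition~\ref{hoch}(3), $c_1$
is cohomologous to $[\xi,\zeta]$ for some cocycle $\xi\in C^1_{w-2}.$ We
have $[\xi,\mu^{(0)}]=0$ and $w-2>0.$ Hence $\exp(-\mathrm{ad}\,\xi)$ leaves
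$\mu$ unchanged in orders below $w,$ and subtracts $h[\xi,\zeta]$ in order
$w.$ The remaining difference in order $w$ is exact and can be removed.
Induction on $w$ completes the proof. $\square$

\vspace{0.1in}

To pass from finitely many arities to all of them we use the following
form of an argument of Kaledin [Ka], [Lu].

\begin{prop}\label{kaledin}
Let $R\subset R'$ be evenly graded commutative $\Q$-algebras such that $R$
is a direct summand of the $R$-module $R'.$ Let $\mu$ be a minimal
$R$-linear $A_\infty$-structure on a free module of finite rank. Suppose
that for each $k$ the base change of $\mu$ to $R'$ is isomorphic to a
structure $\mu'$ with $\mu'_3=\dots=\mu'_k=0.$ Then $\mu$ is formal over $R.$
\end{prop}

\emph{Proof:} Let $k\ge 3$ and assume inductively that $\mu_r=0$ for
$2<r<k.$ View $A_\infty$-structures as coderivations of the tensor
coalgebra, and let $E$ be the coderivation that counts tensor factors. Then
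$[E,\mu'_r]=(1-r)\mu'_r,$ so $[E,\mu']=-\mu'$ in arities up to $k.$
Transporting $E$ by the isomorphism gives a coderivation $E'$ over $R'$
with $E'_1=\mathrm{Id}$ and $[E',\mu]=-\mu$ in arities up to $k.$ In arity
$k$ this equation reads
$$(k-2)\mu_k=[E'_{k-1},\mu_2].$$
Project the coefficients of $E'_{k-1}$ to $R.$ We see that $\mu_k$ is a
coboundary over $R.$ It can therefore be removed by an isomorphism that is
the identity in arities below $k-1.$ The composition of these isomorphisms
over all $k$ converges. $\square$

\head{Equivariant Fukaya categories.}
We need equivariant Floer cohomology together with its products. The
additive theory is constructed in [HLS] and [Ca]. For the products we use
the Fukaya category of a symplectic fibration, following Savelyev [Sa] and
Oh and Tanaka [OT]. The construction is simple in our setting, and we
describe it.

Let $Y$ be a Stein manifold with an exact K\"ahler form and a complex volume
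form. Suppose that a compact connected group $G$ preserves these
structures. By a \emph{brane} we mean a closed, simply connected,
$G$-invariant Lagrangian with a grading and a spin structure. We replace
$G$ by a finite cover that acts on the spin structures; this does not
change $R_G.$ Let $\Fuk(Y)$ be the usual Fukaya category [Se] of these
branes. As in [SS], all perturbations are compactly supported, and
holomorphic curves are confined by an invariant exhausting
plurisubharmonic function.

To a smooth simplex $\sigma$ in $BG$ we assign an $A_\infty$-category
$\Fuk(\sigma).$ Its objects are the pairs $(i,L),$ where $i$ is a vertex of
$\sigma$ and $L$ is a brane, regarded as lying in the fiber of
$EG\times_GY$ over $i.$ For each pair of objects, choose a $G$-connection
and a Floer datum in this bundle over the segment joining their vertices.
For each longer sequence of objects, choose the following data over the
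moduli space of punctured discs, consistently with gluing and with the
choices on the ends:
\begin{itemize}
\item a map from each disc to the face spanned by the vertices involved,
taking boundary arcs to vertices and strip-like ends to segments;
\item a flat $G$-connection on the pulled back principal bundle;
\item a perturbation datum in the associated bundle with fiber $Y.$
\end{itemize}
Discs and simplices are contractible, so each of these choices is made from
a contractible space. We make them by induction on $\dim\sigma,$ compatibly
with faces.

The operations count pseudoholomorphic sections. In a flat trivialization,
these are solutions of the usual Floer equation in $Y.$ Their boundary
conditions are the branes themselves, because the branes are invariant.
Compactness, transversality and signs are thus as in [Se].

The objects $(i,L)$ and $(j,L)$ are isomorphic, through the unit in their
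Floer cohomology. Hence every face inclusion is a quasi-equivalence, and
the categories $\Fuk(\sigma)$ form a local system on $BG$ with fiber
$\Fuk(Y).$ Units compose to units, and $\HF^{<0}(L,L)=0.$ So each brane
determines a section of this local system, with no higher homotopies left
to choose.

Replace the fibers by differential graded categories and take derived
global sections of the morphism complexes, using Sullivan's polynomial
forms. The result is a differential graded category $\Fuk_G(Y)$ whose
objects are the branes. It is linear over the commutative algebra of forms
on $BG.$ Since $R_G$ is a polynomial ring, it maps quasi-isomorphically to
that algebra, and $\Fuk_G(Y)$ becomes $R_G$-linear. Its morphism complexes
are $\CF_G(L,L'),$ and their cohomology is
$$\HF_G(L,L')=\rH^*(BG,\CF(L,L')).$$
Only the following three standard properties will be used. Our proofs
apply to any model of equivariant Floer theory that has them.

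\vspace{0.05in}
(E1) \emph{Base change.} There is a spectral sequence from
$R_G\otimes\HF(L,L')$ to $\HF_G(L,L').$ For a homomorphism $G'\to G,$
restriction identifies $\Fuk_G(Y)\otimes^{L}_{R_G}R_{G'}$ with a full
subcategory of $\Fuk_{G'}(Y).$ Indeed, $BG$ is simply connected and
$\HF(L,L')$ is finite-dimensional. The local system $\CF(L,L')$ is therefore
a finite extension of shifted constant ones, and for those the assertions
are clear.

\vspace{0.05in}
(E2) \emph{Normalization.} There is an isomorphism of $R_G$-algebras
$\HF_G(L,L)\cong\rH^*_G(L).$ The multiplicative comparison of $\CF(L,L)$
with cochains on $L$ (see [Ab]) depends only on contractible choices, and is
carried out over each simplex as above. Global sections of the local system
of cochains on $L$ are the cochains on $EG\times_GL.$

\vspace{0.05in}
(E3) \emph{Invariance.} The usual fully faithful comparison functors lift
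to $R_G$-linear ones when the geometric data are invariant. We need this
for monodromy maps, for paths of exact K\"ahler forms together with
branes, and for inclusions of open subsets that holomorphic polygons cannot
leave. Each such functor is composed of two kinds of steps. One is transport
by a symplectomorphism, obtained from parallel transport or Moser's method;
it is equivariant if the forms and cutoff functions are invariant. The other
is the inclusion of two choices of Floer data into one category
[Se, Section 10]; this can be done over each simplex. A map of local systems
that is a quasi-isomorphism on a fiber is a quasi-isomorphism on global
sections.

\begin{prop}\label{lift}
Let $M,M'$ be twisted complexes over $\Fuk_G(Y).$ Suppose that their images
over $\Fuk(Y)$ are both isomorphic to the same brane $L\cong(\S^2)^n.$ Then
$M$ and $M'$ are isomorphic.
\end{prop}

\emph{Proof:} For each of the four pairs formed from $M$ and $M',$ the
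nonequivariant morphisms lie in even nonnegative degrees. By the spectral
sequence of (E1), forgetting equivariance is bijective on morphisms of
degree zero. So a pair of mutually inverse isomorphisms lifts to such a
pair. $\square$

\head{Adding marked points.}
Let $Y_{n,m}$ be the variety of triples of polynomials $(Q,U,V)$ such that
$Q$ is monic of degree $n,$ the degrees of $U$ and $V$ are less than $n,$ and
$Q$ divides $p_m+UV.$ The circle acts by
$(Q,e^{i\theta}U,e^{-i\theta}V).$ Writing
$$M(z)=\begin{pmatrix}Q&U\\V&(p_{2n}+UV)/Q\end{pmatrix}$$
identifies $Y_{n,2n}$ with $Y_n,$ equivariantly for $U(1).$

At a root $z$ of $Q,$ the point $(U(z),V(z),z)$ lies on the surface
$uv+p_m(z)=0.$ In this way $Y_{n,m}$ is an open subset of the Hilbert scheme
of $n$ points on that surface [M]. An arc $\gamma$ joining two roots of
$p_m$ defines an invariant sphere $\{z\in\gamma,\ |u|=|v|\}.$ Draw the cups
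of a compact weight $a$ in the upper half-plane, and let $L_a$ be the
product of the $n$ spheres. It is Lagrangian for an exact K\"ahler form that
is a product form away from the diagonal, and by averaging we take this
form to be invariant.

For $m=2n,$ Manolescu [M, Section 4] identifies these products with the
iterated vanishing cycles by deforming the K\"ahler form. The forms and
cutoffs in that deformation can be taken $U(1)$-invariant (compare [HLS]).
By (E3), either model computes $\cA^n_{U(1)}.$

We use the following theorem of Mak and Smith.

\vspace{0.05in}
(MS) \emph{In characteristic zero, and for suitable gradings of the $L_a,$
the $A_\infty$-algebra $\bigoplus_{a,b}\CF(L_a,L_b)$ of the compact weights
in $Y_{n,m}$ is quasi-isomorphic to $H_{n,m},$ compatibly with the
idempotents.}
\vspace{0.05in}

This is the compact part of their symplectic extended arc algebra. Its
cohomology is computed in [MS, Sections 6, 7] and its formality is proved in
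[MS, Sections 8, 9]. Their cylindrical model is compared with the usual one
in [MS, Section 4].

Let $\cA_{n,m}=\bigoplus_{a,b}\CF_{U(1)}(L_a,L_b)$ be the equivariant version
of this algebra.

\begin{prop}\label{embed}
The algebra $\cA^n_{U(1)}$ is quasi-isomorphic over $\Q[h]$ to the
idempotent subalgebra of $\cA_{n,m}$ on the matchings of the first $2n$
points.
\end{prop}

\emph{Proof:} Choose an open round disc $\Omega\subset\C,$ with center
$z_0,$ that contains the arcs of these matchings and none of the points
$2n+1,\dots,m.$ Let $Y_{n,m}(\Omega)$ be the open Stein subset on which all
roots of $Q$ lie in $\Omega.$ The maximum of $|z-z_0|$ over the roots of $Q$
is an invariant plurisubharmonic function. If perturbation data are
supported in $Y_{n,m}(\Omega),$ the maximum principle confines all polygons
with boundary on our Lagrangians to this subset. The same holds in
$Y_{n,2n}.$

On $\Omega$ we can write $p_m=g^2p_{2n}$ with $g$ holomorphic and nowhere
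zero. The map
$$(Q,U,V)\longmapsto(Q,\ gU \bmod Q,\ gV\bmod Q)$$
is an equivariant biholomorphism $Y_{n,2n}(\Omega)\to Y_{n,m}(\Omega),$ and
it takes each $L_a$ to $L_a.$ Under this identification, the segment between
the two K\"ahler forms consists of invariant exact K\"ahler forms for which
all the $L_a$ are Lagrangian. Now apply (E3). $\square$

\head{Formality.}
We can now prove Theorem~\ref{formal}.

\vspace{0.07in}
{\bf 1.} \emph{The circle.} By (MS) and (K1), each group $\HF(L_a,L_b)$ in
$Y_{n,m}$ lives in degrees of one parity. The spectral sequence of (E1)
collapses, so the cohomology of $\cA_{n,m}$ is free over $\Q[h].$ Homotopy
transfer then gives a strictly unital minimal model over $\Q[h].$ By (E1),
its reduction modulo $h$ is a minimal model of the nonequivariant algebra,
and by (MS) this reduction is $A_\infty$-isomorphic to $H_{n,m}.$ Extend the
components of that isomorphism $\Q[h]$-linearly and use them to transport
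the structure. This presents $\cA_{n,m}$ as a deformation of $H_{n,m}.$

The deformation is nondegenerate. Indeed, by (E2) the endomorphism ring of
$L_a$ is $\rH^*_{U(1)}((\S^2)^n),$ and restriction to the fixed points embeds
this ring in a product of copies of $\Q[h].$

Fix $k\ge2$ and take $m$ large. By Proposition~\ref{rigid}, $\cA_{n,m}$ has
a minimal model that agrees with $\widetilde H$ in arities up to $k.$ By
Propositions~\ref{model} and~\ref{embed}, $\cA^n_{U(1)}$ has a minimal model
that agrees with $H^n_{U(1)}$ in arities up to $k.$ The last statement does
not involve $m,$ and holds for every $k.$ Thus the cohomology algebra of
$\cA^n_{U(1)}$ is $H^n_{U(1)},$ and Proposition~\ref{kaledin} with
$R=R'=\Q[h]$ gives formality.

\vspace{0.07in}
{\bf 2.} \emph{The group $SU(2).$} Its maximal torus acts on $Y_n$ as the
double cover of $U(1).$ The corresponding base change is
$\Q[t]\to\Q[h],$ $t\mapsto h^2/4.$ By (E1) it takes $\cA^n_{SU(2)}$ to
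$\cA^n_{U(1)}.$ It also takes $H^n_{SU(2)}$ to $H^n_{U(1)},$ by the
substitution $X\mapsto X-h/2.$ As before, the cohomology algebra $B$ of
$\cA^n_{SU(2)}$ is free over $\Q[t].$ Step 1 and Proposition~\ref{kaledin}
show that $\cA^n_{SU(2)}$ is formal.

Step 1 also gives an isomorphism of graded $\Q[h]$-algebras
$$\phi:B\otimes_{\Q[t]}\Q[h]\lra H^n_{SU(2)}\otimes_{\Q[t]}\Q[h].$$
Let a bar denote conjugation by $h\mapsto-h.$ The automorphism
$u=\phi^{-1}\bar\phi$ is the identity modulo $h$ and preserves degrees, so
it is unipotent. It satisfies $\bar u=u^{-1}.$ Put
$u^{1/2}=\exp(\frac12\log u).$ Then $\phi u^{1/2}$ is an algebra
isomorphism fixed by the bar. It restricts to an isomorphism
$B\cong H^n_{SU(2)}.$

\vspace{0.07in}
{\bf 3.} \emph{Other groups.} The double cover $SU(2)\times U(1)$ of $U(2)$
acts on both $Y_n$ and $\S^2$ through its first factor. Hence both
$\cA^n_{U(2)}$ and $H^n_{U(2)}$ are obtained from their $SU(2)$ versions by
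the base change $t\mapsto t+h^2/4.$ A further base change along
$R_{U(2)}\to R_G$ gives the general case. $\square$

\head{Braids.}
Let $\cD$ be the triangulated category of twisted complexes over
$\Fuk_G(Y_n)$ that is generated by the $L_a.$ Theorem~\ref{formal}
identifies $\cD$ with the category of differential graded $H^n_G$-modules
generated by the projective modules $P_a,$ and takes $L_a$ to $P_a.$

The complexes of bimodules assigned to the elementary braids in [Kh2] are
defined for the system $\cF_G,$ and they are invertible by [BN]. After the
bigrading is collapsed they give $R_G$-linear autoequivalences
$\sigma_i^{\pm1}$ of $\cD.$ Their effect on the generators is as follows.

\vspace{0.05in}
($\ast$) If $a$ contains the arc $(i,i+1),$ then $\sigma_i^{\pm1}P_a$ is a
shift of $P_a.$ Otherwise, let $b$ be the matching obtained from $a$ by the
saddle move that creates this arc. Then $\sigma_i^{\pm1}P_a$ is a shift of
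the cone of the saddle map between $P_a$ and $P_b,$ whose direction depends
on the sign. The saddle map spans the space of morphisms of degree one,
and there are no morphisms of lower degree.
\vspace{0.05in}

Write $\tau_i^{\pm1}$ for the monodromy functors on $\Fuk_G(Y_n).$ For the
trivial group, Abouzaid and Smith [AS2, Section 7] prove that the monodromy
preserves $\cD$ and corresponds to Khovanov's action under an equivalence
taking $L_a$ to $P_a.$ So the nonequivariant objects $\tau_i^{\pm1}L_a$ are
described by ($\ast$), with the same directions and shifts. We adopt their
conventions for the $\sigma_i.$ We will not have to compare the equivariant
functors themselves.

\begin{prop}\label{braid}
For every braid word $\beta$ on $2n$ strands and every matching $a,$ the
objects $\tau_\beta L_a$ and $\sigma_\beta P_a$ are isomorphic.
\end{prop}

\emph{Proof:} First let $\beta$ be a generator or the inverse of one. By (E1),
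an equivariant saddle map remains nonzero when equivariance is forgotten.
The twisted complex $\sigma_i^{\pm1}P_a$ is therefore nonequivariantly
isomorphic to the brane $\tau_i^{\pm1}L_a.$ By Proposition~\ref{lift} the two
are isomorphic equivariantly. In particular, the functors $\tau_i^{\pm1}$
preserve $\cD.$

Let $\Gamma$ be the group of isomorphism classes of exact $R_G$-linear
autoequivalences $g$ of $\cD$ with $gP_a\cong P_a$ for all $a.$ The functor
$\sigma_i^{\mp1}\tau_i^{\pm1}$ is fully faithful and fixes the generators, so
it belongs to $\Gamma.$

Any $g\in\Gamma$ takes each saddle map to a nonzero multiple of itself, and
so preserves the isomorphism class of its cone. By ($\ast$) we get
$g\sigma_i^{\pm1}P_a\cong\sigma_i^{\pm1}P_a$ for all $a.$ This says that
$\sigma_i$ normalizes $\Gamma.$ Induction on the length of $\beta$ now gives
$\tau_\beta\in\sigma_\beta\Gamma,$ and the proposition follows. $\square$

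\vspace{0.1in}

\emph{Proof of Theorem~\ref{main}:} By Theorem~\ref{formal} and
Proposition~\ref{braid}, there is an $R_G$-linear quasi-isomorphism
$$\CF_G\bigl(L_\circ,(\beta\times1)L_\circ\bigr)\simeq
\Hom_{H^n_G}\bigl(P_\circ,\sigma_{\beta\times1}P_\circ\bigr).$$
By the construction of the bimodules [Kh2], the right side is a shift of
$\cF_G(D),$ where $D$ is the closed braid diagram. The shift does not depend
on $G.$ It is therefore the one found in [AS2] for the trivial group, which
is the shift in the definition of $\Kh_{\mathrm{symp},G}.$ $\square$

\head{Lee's theory and the Rasmussen invariant.}
Let $G=SU(2).$ The isomorphism just constructed respects the action of
$$\rH^*_G(L_\circ)\cong\End(P_\circ)=\Q[t][X_1,\dots,X_n]/(X_i^2-t).$$
The degree two elements of this ring with square $t$ are exactly the
$\pm X_i.$ So any class $X\in\rH^2_G(L_\circ)$ with $X^2=t$ acts, up to
sign, as the usual base point operator on $\rH(\kappa,\cF_G).$ The sign does
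not affect the isomorphism type of a graded $\Q[X]$-module.

For a knot, it is shown in [Kh3] that $\rH(\kappa,\cF_G)$ modulo torsion is
a free $\Q[X]$-module of rank one. Its generator lies in homological degree
$0$ and, in our normalization, in quantum degree $s(\kappa)+1.$ Writing
$\{k\}$ for a shift up by $k,$ we obtain the following.

\begin{corollary}\label{module}
For a knot $\kappa,$
$$\Kh_{\mathrm{symp},SU(2)}(\kappa)\cong\Q[X]\{-s(\kappa)-1\}\oplus
\bigoplus_r \bigl(\Q[X]/(X^{m_r})\bigr)\{k_r\},$$
where the torsion summands are those of Lee's graded theory, in the
grading $i-j.$
\end{corollary}

This gives Corollary~\ref{ras} for $SU(2),$ and the case of $U(1)$ follows by
the flat base change $t\mapsto h^2/4.$ Since Theorem~\ref{main} holds on the
chain level, it also identifies the $t$-adic spectral sequences of the two
complexes. Lee's spectral sequence, in its graded form, is thus the spectral
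sequence of the Borel construction.

\head{Example.} For the left-handed trefoil, Seidel and Smith [SS] compute
the ordinary Floer cohomology from a clean intersection
$\S^2\sqcup\mathbb{RP}^3,$ whose components contribute starting in degrees
$1$ and $3.$ Corollary~\ref{module} gives $\Q[X]\{1\}\oplus\Q\{3\},$ with
$s=-2.$ The two summands are the equivariant cohomology groups of the
homogeneous spaces $\S^2=SU(2)/U(1)$ and $\mathbb{RP}^3=SU(2)/\{\pm1\}.$

\vspace{0.1in}

\emph{Remark:} Our results concern rational coefficients and the single
grading $i-j,$ and we have not compared the maps induced by link cobordisms.
Characteristic zero is essential to the method. Modulo a prime $p\le n,$ the
power sums do not generate the ideal of symmetric polynomials of positive
degree, and the proof of Proposition~\ref{hoch}(3) breaks down. We do not know
whether Theorem~\ref{main} holds in positive characteristic.

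\vspace{0.15in}

{\bf References}

\vspace{0.1in}
\parindent 0pt
\parskip 2pt

[Ab] M.~Abouzaid, A topological model for the Fukaya categories of
plumbings, \emph{J. Differential Geom.} 87 (2011).

[AS1] M.~Abouzaid and I.~Smith, The symplectic arc algebra is formal,
\emph{Duke Math. J.} 165 (2016), arXiv:1311.5535.

[AS2] M.~Abouzaid and I.~Smith, Khovanov homology from Floer cohomology,
\emph{J. Amer. Math. Soc.} 32 (2019), arXiv:1504.01230.

[AHM] A.~Alishahi, K.~Hendricks and C.~Y.~Mak, Symmetries of symplectic
Khovanov--Rozansky homology, arXiv:2611.23437.

[BN] D.~Bar-Natan, Khovanov's homology for tangles and cobordisms,
\emph{Geom. Topol.} 9 (2005).

[BW] S.~Barmeier and Z.~Wang, $A_\infty$ deformations of extended Khovanov
arc algebras and Stroppel's conjecture, arXiv:2211.03354.

[BGS] A.~Beilinson, V.~Ginzburg and W.~Soergel, Koszul duality patterns in
representation theory, \emph{J. Amer. Math. Soc.} 9 (1996).

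[BDDHMS] C.~Bowman, M.~De Visscher, A.~Dell'Arciprete, A.~Hazi, R.~Muth and
C.~Stroppel, Faithful covers of Khovanov arc algebras, arXiv:2411.15788.

[Br] T.~Braden, Perverse sheaves on Grassmannians, \emph{Canad. J. Math.}
54 (2002).

[BLPPW] T.~Braden, A.~Licata, C.~Phan, N.~Proudfoot and B.~Webster,
Localization algebras and deformations of Koszul algebras,
\emph{Selecta Math.} 17 (2011).

[BS1] J.~Brundan and C.~Stroppel, Highest weight categories arising from
Khovanov's diagram algebra I: cellularity, \emph{Mosc. Math. J.} 11 (2011).

[BS2] J.~Brundan and C.~Stroppel, Highest weight categories arising from
Khovanov's diagram algebra II: Koszulity, \emph{Transform. Groups} 15
(2010), arXiv:0806.3472.

[Ca] G.~Cazassus, Equivariant Lagrangian Floer homology via cotangent
bundles of $EG_N,$ \emph{J. Topol.} 17 (2024).

[Gi] V.~Ginzburg, Perverse sheaves and $\C^*$-actions,
\emph{J. Amer. Math. Soc.} 4 (1991).

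[Go] S.~Gong, On the Kronheimer--Mrowka concordance invariant,
\emph{J. Topol.} 14 (2021).

[HO] M.~Hedden and P.~Ording, The Ozsv\'ath--Szab\'o and Rasmussen
concordance invariants are not equal, \emph{Amer. J. Math.} 130 (2008).

[HLS] K.~Hendricks, R.~Lipshitz and S.~Sarkar, A simplicial construction of
$G$-equivariant Floer homology, \emph{Proc. London Math. Soc.} 121 (2020).

[Ka] D.~Kaledin, Some remarks on formality in families,
\emph{Mosc. Math. J.} 7 (2007).

[Kh1] M.~Khovanov, A categorification of the Jones polynomial,
\emph{Duke Math. J.} 101 (2000).

[Kh2] M.~Khovanov, A functor-valued invariant of tangles,
\emph{Algebr. Geom. Topol.} 2 (2002).

[Kh3] M.~Khovanov, Link homology and Frobenius extensions,
\emph{Fund. Math.} 190 (2006).

[KR] M.~Khovanov and L.~Rozansky, Positive half of the Witt algebra acts on
triply graded link homology, \emph{Quantum Topol.} 7 (2016).

[L] E.~S.~Lee, An endomorphism of the Khovanov invariant,
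\emph{Adv. Math.} 197 (2005).

[Lu] V.~Lunts, Formality of DG algebras (after Kaledin),
\emph{J. Algebra} 323 (2010).

[MS] C.~Y.~Mak and I.~Smith, Fukaya--Seidel categories of Hilbert schemes
and parabolic category $\mathcal O,$ \emph{J. Eur. Math. Soc.} 24 (2022),
arXiv:1907.07624.

[M] C.~Manolescu, Nilpotent slices, Hilbert schemes, and the Jones
polynomial, \emph{Duke Math. J.} 132 (2006).

[OT] Y.-G.~Oh and H.~L.~Tanaka, Continuous and coherent actions on wrapped
Fukaya categories, arXiv:1911.00349.

[R] J.~Rasmussen, Khovanov homology and the slice genus,
\emph{Invent. Math.} 182 (2010).

[Sa] Y.~Savelyev, Global Fukaya category I,
\emph{Int. Math. Res. Not.} (2023).

[Se] P.~Seidel, Fukaya categories and Picard--Lefschetz theory, European
Mathematical Society, 2008.

[SS] P.~Seidel and I.~Smith, A link invariant from the symplectic geometry
of nilpotent slices, \emph{Duke Math. J.} 134 (2006).

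[St] C.~Stroppel, Parabolic category $\mathcal O,$ perverse sheaves on
Grassmannians, Springer fibres and Khovanov homology,
\emph{Compos. Math.} 145 (2009).

\end{document}
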